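\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor} \DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hilb}{Hilb} \DeclareMathOperator{\GradAlg}{GradAlg}
\DeclareMathOperator{\GL}{GL} \DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\length}{length} \DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\str}{str} \DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mm}{\mathfrak m} \newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g} \newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t} \newcommand{\fo}{\mathfrak o}
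\newcommand{\bA}{\mathbb A} \newcommand{\bE}{\mathbb E}
\newcommand{\ba}{\mathbf a} \newcommand{\bc}{\mathbf c}
\newcommand{\cD}{\mathcal D} \newcommand{\eps}{\varepsilon}

\begin{document}
\title{Unobstructed Artinian algebras of codimension three are licci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace*{-0.75in}

\begin{abstract}
\noindent We determine the smooth locus of the Hilbert scheme of points of
$\bA^3$ over an algebraically closed field of characteristic zero. A point is
smooth if and only if its ideal is licci, that is, in the linkage class of a
complete intersection. As a consequence, a Cohen-Macaulay ideal $I$ of
codimension three in a power series ring which is generically a complete
intersection is licci if and only if its twisted conormal module
$I\otimes\omega$ is Cohen-Macaulay. The proof shows that smoothness forces a
large torus to act on the universal family, and then studies the weights of
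this torus under linkage.

\noindent {\bf AMS Subject Classification.} 14C05, 13C40, 14M06, 13D10, 13D02.

\noindent {\bf Keywords}. Artinian algebra, Hilbert scheme, licci, linkage,
unobstructed, rigid algebra, canonical module, normal module.
\end{abstract}

\section{Introduction}

The aim of this paper is to find all unobstructed Artinian quotients of
$k[x,y,z]$, where $k$ is an algebraically closed field of characteristic zero.
A quotient $A=k[x,y,z]/I$ of length $d$ is {\it unobstructed} if
$\Hilb^d(\bA^3)$ is smooth at $(A)$. We call $I$ {\it licci} if at each point
of its support it can be linked, in the local ring and in finitely many steps,
to a complete intersection (CI).

Linkage preserves unobstructedness (\cite{Bu}, \cite{K88}), so licci algebras
are unobstructed. This reaches further than the vanishing of obstruction
spaces. In \cite{K07} Kleppe proves a conjecture of Iarrobino on level algebras
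of type two with the help of an algebra whose obstruction space is non-zero,
and it is a chain of eight links which shows that this algebra is a smooth
point. We prove that, once all deformations are taken into account, linkage
explains every smooth point.

\begin{theorem}\label{main}
Let $A=k[x,y,z]/I$ have finite length $d$. The following are equivalent.

(i) \ \ $\Hilb^d(\bA^3)$ is smooth at $(A)$.

(ii) \ $I$ is licci.

(iii) $A$ is smoothable and $\dim\Hom(I,A)=3d$.
\end{theorem}

The new implication is (i) $\Rightarrow$ (ii). That smooth points are licci is
part of a conjecture of Jelisiejew, Ramkumar and Sammartano, who proved it for
monomial ideals \cite{JRS}. Their conjecture also involves broken Gorenstein
structures, which we do not treat. The survey \cite{J} describes what is known
about $\Hilb^d(\bA^3)$. It mentions further unpublished work of these authors,
which we have not seen.

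Theorem~\ref{main} has a counterpart in every dimension. Let $\omega$ denote
the canonical module. Herzog \cite{He} showed that Cohen-Macaulayness of
$I\otimes\omega$ is a strong form of unobstructedness. By Buchweitz and Ulrich
(\cite{BU}, see also \cite{KMMNP}) the lower local cohomology of this module is
invariant under linkage, and its non-vanishing is a standard way of showing
that an ideal is not licci. In codimension three this test turns out to be
complete.

\begin{corollary}\label{maincor}
Let $I\subset S=k[[x_1,\dots,x_n]]$ be an ideal of codimension three which is
generically a CI, and suppose $A=S/I$ is Cohen-Macaulay. Let
$\bar A=k[[x_1,x_2,x_3]]/\bar I$ be an Artinian reduction of $A$. Then
$$I \text{ is licci}\iff I\otimes_S\omega_A\text{ is Cohen-Macaulay}\iff
\dim\Hom(\bar I,\bar A)=3\length\bar A\ .$$
\end{corollary}

For instance the cone over $d$ distinct points of $\mathbb P^3$ is licci at its
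vertex if and only if an Artinian reduction satisfies
$\dim\Hom(\bar I,\bar A)=3d$. This is a finite computation in linear algebra.

Both results come from a theorem on rigid algebras. For a perfect ideal
$I\subset S=k[[x_1,\dots,x_n]]$ of grade three put $A=S/I$,
$\omega=\Ext^3_S(A,S)$ and $\Der=\bigoplus S\,\partial/\partial x_i$. We say
that $I$ satisfies (H) if

\medskip
(H1) \ \ $\Der\to N:=\Hom_S(I,A)$, $\theta\mapsto\theta|_I$, is surjective
($A$ is rigid), and

(H2) \ \ $C:=I\otimes_S\omega$ is Cohen-Macaulay.

\medskip\noindent
The universal ideal satisfies (H) over the smooth locus of the Hilbert scheme.

\begin{theorem}\label{rigid}
A perfect ideal of grade three which satisfies {\rm (H)} and is generically a
CI is licci.
\end{theorem}

In Section 2 we show that under (H) the symmetries of a resolution of $I$ form
a maximal isotropic subalgebra for the supertrace form. This produces a torus
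whose dimension is the second Betti number of $A$. Section 3 concerns linkage.
In Section 4 we construct a quadratic form on the weights of the torus which is
invariant under linkage, and we prove one numerical identity for the weights of
the variables. In Section 5 we restrict the resolution of a minimal
counterexample to the coordinate axes. This shows that all terms of the
identity have the same sign. So they vanish, and a contradiction follows.

Some of the ideas have antecedents. Generic links are due to Huneke and Ulrich
\cite{HU}. Guerrieri, Ni and Weyman (\cite{GNW1}, \cite{GNW2}) describe licci
ideals of grade three by means of Kac-Moody groups. In their work one finds an
ideal defining the non-licci locus, gradings of generic licci ideals with all
first syzygies in one degree, and links acting through a Weyl group. These
suggested the ideal $J$, the grading $\sigma$ and the space $\bE$ below, but we
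use none of their results. The argument for Proposition~\ref{torus}(i) is
familiar from the theory of Lagrangian subalgebras \cite{Ka}.

\subsection{Preliminaries}

Let $\mm$ be the maximal ideal of $S$. Note that
$N=\Hom_A(C,\omega)=\Ext^3_S(C,S)$. We use free resolutions, not necessarily
minimal,
\begin{equation}\label{res}
F:\quad 0\to F_3\to F_2\to F_1\to S\ ,\qquad
(\rank F_1,\rank F_2,\rank F_3)=(m,p,t)\ ,
\end{equation}
of $A$. Thus $p=m+t-1$. Let $\fo(I)\subset\Der\otimes k$ be the space of values
at the origin of the derivations which preserve $I$. Under (H1) we have
$N\otimes k=(\Der\otimes k)/\fo(I)$.

Links are defined for a perfect ideal $I$ of grade three in any Gorenstein
local $k$-algebra with residue field $k$. If $\fa\subset I$ is generated by a
regular sequence of length three, the link $\fa:I$ is again perfect of grade
three, or it is the unit ideal. It is resolved by the dual of a mapping cone
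\cite{PS}. Let $\lk(I)\le\infty$ be the least number of links leading from $I$
to the unit ideal, and let $J(I)$ be the sum of all ideals in the linkage class
of $I$. So $I$ is licci iff $\lk(I)<\infty$, iff $J(I)$ is the unit ideal.
Ideals of grade three which are Gorenstein are licci \cite{W}. So are those in
$S$ which contain an element of order one, because perfect ideals of grade two
are licci \cite{PS}.

Let $f_1,\dots,f_m$ be the images in $S$ of a basis of $F_1$. Choose three
basis vectors, say the first three, adjoin variables $z_{ji}$ ($j\le3<i$), and
put
\begin{equation}\label{std}
f_j'=f_j+\sum_{i>3}z_{ji}f_i\ ,\qquad \fa=(f_1',f_2',f_3')\ ,\qquad
I'=\fa:IS[[z]]\ .
\end{equation}
The $f'_j$ form a regular sequence, and we call $I'$ a {\it standard link} of
$I$. Its ideal is generated by the $f_j'$ and $t$ further elements, and the
mapping cone gives a resolution with ranks $(t+3,p,m-3)$. We always equip $I'$
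with this resolution.

The ring $S[[z]]$ is the complete local ring of the Grassmann bundle of $F_1$
at the $3$-plane $V\subset F_1\otimes k$ spanned by the chosen vectors, and
$\fa$ is the image of the tautological subbundle. Hence $I'$ depends only on
$V$, up to isomorphism, and we also write $I'=I_V$.

\begin{lemma}[cf.\ \cite{HU}]\label{generic}
(a) Let $R\to R'$ be a local homomorphism of Gorenstein local $k$-algebras with
residue field $k$, and let $I\subset R$ be perfect of grade three. If $IR'$ has
grade three, then $J(IR')=J(I)R'$ and $\lk(IR')=\lk(I)$.

(b) If $I\subset S$ is a proper licci ideal, then $\lk(I_V)<\lk(I)$ for
general $V$.
\end{lemma}

\begin{proof}
Let $Z_1$ be a $3\times m$ matrix of variables, and link $IR[Z_1]$ by the three
generic combinations of the generators. Iterating gives the generic links
$I^{(j)}\subset R[Z_1,\dots,Z_j]$. The mapping cone commutes with every base
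change under which the linking elements remain a regular sequence. Thus every
$j$-fold link of $I$ is a specialization of $I^{(j)}$. Conversely a general
$k$-valued specialization is a $j$-fold link, unless the unit ideal is met
earlier.

It follows that $J(I)$ is generated by $I$ and the coefficients of the elements
of all $I^{(j)}$, and that $\lk(I)\le j$ iff $I^{(j)}$ has non-zero image in
$k[Z_1,\dots,Z_j]$. This gives (a). A non-zero image stays non-zero when a
general matrix is substituted for $Z_1$. This gives (b), as the matrices of
rank three form a $\GL_3$-bundle over the Grassmannian.
\end{proof}

Suppose a torus $T$ acts on $S$ and $F$. We choose homogeneous coordinates
$x_i$, of weights $\gamma_i$, and homogeneous bases of $F_1,F_2,F_3$, of
weights $a_i,b_j,c_l$. Weights are linear forms on the space $\ft$ of rational
cocharacters. For a finitely generated equivariant $S$-module $M$ let $[M]$ be
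the alternating sum of the characters of the $\Tor_i^S(M,k)$. If
$[M]=\sum n_\gamma e^\gamma$ and $\Theta$ is a polynomial function on $\ft^*$,
we write $\Theta[M]=\sum n_\gamma\Theta(\gamma)$.

\begin{lemma}\label{char}
(a) $\Theta[M]=0$ if $\deg\Theta<\codim M$. In particular the Herzog-K\"uhl
equations
\begin{equation}\label{HK}
\sum a_i+\sum c_l=\sum b_j\ ,\qquad \sum a_i^2+\sum c_l^2=\sum b_j^2
\end{equation}
hold as identities between functions on $\ft$.

(b) If $I$ is generically a CI and $\deg\Theta\le3$, then
$\Theta[N]=3\,\Theta[A]$.
\end{lemma}

\begin{proof}
The class $[M]$ does not change when we pass to the associated graded module
and then to an initial module (cf.\ \cite{MS}, Ch.\ 8). So it is a sum of terms
$e^\gamma\prod(1-e^{\gamma_i})$ with at least $\codim M$ factors, and (a)
follows. For (b), filter $N$ and $A$ by twists of modules $S/\mathfrak p$ with
$\mathfrak p$ a $T$-stable prime. By (a) only primes of codimension three
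contribute, and the twists do not matter. Each such prime occurs three times as
often for $N$ as for $A$.
\end{proof}

\section{Symmetries of a rigid ideal.}

Let $\mathcal G$ be the group of pairs consisting of a $k$-automorphism
$\varphi$ of $S$ and a $\varphi$-semilinear automorphism of $F$ which equals
$\varphi$ on $S$. Let $G$ be its image in $\prod_{i=1}^3\GL(F_i\otimes k)$.

The analogous groups for $F/\mm^\nu F$ are linear algebraic. For fixed $\nu$
the images of the groups of higher level stabilize to a closed subgroup
$G_\nu$. The maps $G_{\nu+1}\to G_\nu$ are surjective, with unipotent kernel
for $\nu\ge2$, and $\mathcal G=\varprojlim G_\nu$. Hence $G=G_1$ is algebraic,
and every torus in $G$ is the isogenous image of a torus acting on $S$ and $F$.
In characteristic zero the same stabilization takes place for the Lie algebras.
So the Lie algebra $\fl$ of $G$ consists of the reductions modulo $\mm$ of the
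infinitesimal symmetries of $F$ whose derivation vanishes at the origin.

\begin{proposition}\label{torus}
Suppose $I$ satisfies {\rm (H)}.

(i) The image of $G$ in $\GL(F_1\otimes k)\times\GL(F_3\otimes k)$, together
with the scalars, contains a Borel subgroup.

(ii) There is a torus $T$ acting on $S$ and $F$ for which $b_1,\dots,b_p$ is a
basis of $\ft^*$.

(iii) If $\fo(I)=0$ and $[\fl]$ is the character of $\fl$, then
$$[N]=\sum_i(e^{-\gamma_i}-e^{\gamma_i})-[\fl]+\sum_{i,j}e^{b_j-a_i}
+\sum_{j,l}e^{c_l-b_j}-\sum_{i,l}e^{c_l-a_i}\ .$$
\end{proposition}

\begin{proof}
Let $K=(K^{-2}\to\dots\to K^2)$ be the endomorphism complex of the resolution
$F_3\to F_2\to F_1$ of $I$, whose differential we call $\delta$. The cohomology
$\Ext^i_S(I,I)$ of $K$ vanishes for $i<0$ and equals $S,N,C$ for $i=0,1,2$. Fix
bases. For $\theta\in\Der$ the cocycle $\theta(\delta)\in K^1$ represents
$\pm\theta|_I$. So (H1) gives an exact sequence
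\begin{equation}\label{four}
0\to\cD\to\Der\oplus K^0\to K^1\to K^2\to C\to0\ ,
\end{equation}
where $\cD$ is the module of operators $\theta+u$, $u\in K^0$, which commute
with $\delta$. By (H2), $C$ has projective dimension three. Therefore $\cD$ is
free. Moreover $N=\Ext^3_S(C,S)$ gives
\begin{equation}\label{ker}
\ker\bigl(\cD\otimes k\to(\Der\oplus K^0)\otimes k\bigr)=\Tor_3^S(C,k)
=(N\otimes k)^*\ .
\end{equation}

Let $k_i=\rank K^i$. Then $\rank\cD=n+k_0-k_1+k_2$, the space \eqref{ker} has
dimension $n-\dim\fo(I)$, and the image of $\cD$ in $\Der\otimes k$ is
$\fo(I)$. Put $\fg=K^0\otimes k$, and let $\hat\fl\subset\fg$ consist of the
reductions of those $u$ for which $\theta+u\in\cD$ for some
$\theta\in\mm\Der$. Since $k_0-2k_1+2k_2=(m-p+t)^2=1$, we get
$$\dim\hat\fl=k_0-k_1+k_2=\tfrac12(\dim\fg+1)\ .$$
An element $\theta+u$ of $\cD$ acts on $I$ as $\theta$ plus a multiplication,
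because $\Hom(I,S)=S$. Hence $\hat\fl=\fl\oplus k\cdot\mathrm{id}$.

Give $\fg$ the non-degenerate form $\str(uv)$, where $\str$ is the trace on
$F_1\oplus F_3$ minus the trace on $F_2$. The semisimple part of any $u\in\fl$
is tangent to a torus of $G$. So \eqref{HK} shows that $\str(u)=\str(u^2)=0$.
Thus $\fl$ is orthogonal to $\hat\fl$, and by counting dimensions
$\hat\fl^\perp=\fl$.

Let $\fg_+=\mathfrak{gl}(F_1\otimes k)\oplus\mathfrak{gl}(F_3\otimes k)$. The
orthogonal complement in $\fg_+$ of the projection of $\hat\fl$ is
$\fl\cap\fg_+$. This is the Lie algebra of the subgroup of $G$ acting trivially
on $F_2\otimes k$. By the second equation of \eqref{HK} that subgroup contains
no non-trivial torus. So $\fl\cap\fg_+$ lies in the nilradical of a Borel
subalgebra of $\fg_+$, and the projection of $\hat\fl$ contains this Borel
subalgebra. This proves (i).

By (i), $G$ has rank at least $m+t-1=p$. By \eqref{HK} the $b_j$ have no common
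zero among the non-zero rational cocharacters of a maximal torus of $G$.
Lifting this torus gives (ii).

Finally, the kernel of $\cD\to\Der$ is the module of $0$-cocycles of $K$, of
class $1+[K^{-1}]-[K^{-2}]$, and the cokernel is $N$. If $\fo(I)=0$, then
$N\otimes k=\Der\otimes k$, and \eqref{ker} shows
$[\cD]=\sum e^{\gamma_i}+[\fl]+1$. We get (iii).
\end{proof}

\begin{example}
Let $I$ be generated by a variable $x$ and the maximal minors of a generic
$2\times3$ matrix. Then $(m,p,t)=(4,5,2)$ and $\dim\fg=45$, so $\dim\fl=22$.
Indeed row and column operations give $12$ dimensions, scaling $x$ gives $1$,
adding minors to $x$ gives $3$, and adding multiples of $x$ to the entries
gives $6$.
\end{example}

\begin{corollary}\label{gci}
If $I$ satisfies {\rm (H)} and $S/\sqrt I$ is regular, then $I$ is a CI.
\end{corollary}

\begin{proof}
Take $F$ minimal and $T$ as in Proposition~\ref{torus}(ii). Choose homogeneous
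coordinates with $\sqrt I=(x_1,x_2,x_3)$. Then $F/(x_4,\dots,x_n)F$ is a minimal
resolution over $k[[x_1,x_2,x_3]]$. A subtorus which fixes $x_1,x_2,x_3$
therefore acts trivially on $F\otimes k$, and so it is trivial. Hence $p\le3$,
which forces $m=3$.
\end{proof}

\section{Linkage of rigid ideals.}

Let $I$ and $I'$ be linked by $\fa$, and let $\eps^2=0$. Linkage in $S[\eps]$
is a bijection between the flat first order deformations of the pair
$\fa\subset I$ and those of the pair $\fa\subset I'$. This is immediate from
the mapping cone, cf.\ \cite{K88}.

\begin{lemma}\label{tangent}
(a) For $n=3$ the number $\dim\Hom(I,A)-3\length A$ is invariant under linkage.

(b) Let $I$ be generically a CI and let $\bar A=\bar S/\bar I$ be an Artinian
reduction of $A$, with $\bar S$ regular of dimension three. Then {\rm (H2)}
holds iff $\dim\Hom(\bar I,\bar A)=3\length\bar A$.
\end{lemma}

\begin{proof}
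(a) The deformations of $\fa\subset I$ map onto $\Hom(I,A)$ with kernel
$\Hom(\fa,I/\fa)$, which has dimension $3\length(S/I')$. Compare with the same
count for $I'$.

(b) The module $C\otimes\bar S=\bar I\otimes\omega_{\bar A}$ is dual to
$\Hom(\bar I,\bar A)$. Its length is at least the multiplicity of $C$ with
respect to the system of parameters, with equality iff $C$ is Cohen-Macaulay.
This multiplicity is $3\length\bar A$.
\end{proof}

\begin{proposition}\label{keep}
Suppose $I$ is generically a CI and satisfies {\rm (H)}. Then so does every
standard link $I'$ which is not the unit ideal.
\end{proposition}

\begin{proof}
We use the notation of \eqref{std} and write $I$ for $IS[[z]]$. The $f'_j$
generate $I$ at its minimal primes. So $I$ and $I'$ have no minimal prime in
common, and $I'=\fa$ at the minimal primes of $I'$. Now (H2) for $I'$ follows
from Lemma~\ref{tangent}, applied to a reduction modulo parameters of
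$S[[z]]/\fa$.

Let $I'_\eps$ be a first order deformation of $I'$. Lift the $f_j'$ to elements
$f_j'+\eps h_j$ of $I'_\eps$, and link to get a deformation of $I$. By (H1) we
may assume that the latter is trivial, after applying an automorphism
$1+\eps\theta$. Then $h_j\in I=\fa+(f_4,\dots,f_m)$. The derivations
$\partial/\partial z_{ji}$ preserve $I$, and with them we can arrange
$h_j\in\fa$. Then $I'_\eps=\fa[\eps]:I[\eps]$ is trivial. This proves (H1).
\end{proof}

The next result says that a general link can be found among the finitely many
standard links of any given basis. We will apply it to homogeneous bases.

\begin{proposition}\label{choose}
Suppose $I$ is a proper licci ideal satisfying {\rm (H)}, and fix a basis of
$F_1$. Then some standard link $I'$ has $\lk(I')<\lk(I)$ and has the property
that $\fo(I')$ contains the whole inverse image of $\fo(I)$ under the
projection of tangent spaces. In particular $\fo(I')$ contains all the
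$z$-directions.
\end{proposition}

\begin{proof}
By Proposition~\ref{torus}(i) an orbit of $G$ in the Grassmannian of $3$-planes
in $F_1\otimes k$ contains all planes complementary to a certain subspace of
codimension three. One such plane $V$ is spanned by basis vectors. The number
$\lk(I_V)$ is constant on $G$-orbits, so $\lk(I_V)<\lk(I)$ by
Lemma~\ref{generic}(b).

A derivation preserving $I$ lifts to $\cD$. An element of $\cD$ defines a
derivation on the Grassmann bundle which preserves $\fa$ and $I$, hence $I_V$.
Those whose derivation on $S$ vanishes at the origin give all tangent vectors
to the Grassmannian at $V$, since the orbit is open.
\end{proof}

\begin{lemma}\label{flow}
Suppose $I$ satisfies {\rm (H1)} and is linked by $(f_1,f_2,f_3)$ to a proper
ideal $I'$. For every $g\in I'$ there is a derivation $\theta$ with
$\theta(f_1)\equiv g \pmod I$ and $\theta(J(I))\subset J(I)$.
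\end{lemma}

\begin{proof}
Link $I'[\eps]$ by $(f_1+\eps g,f_2,f_3)$. The result $I_\eps$ is a first order
deformation of $I$ containing $f_1+\eps g$. By (H1) it equals
$(1+\eps\theta)I[\eps]$ for some $\theta$, and then $\theta(f_1)\equiv g$. By
Lemma~\ref{generic}(a),
$$(1+\eps\theta)\,J(I)[\eps]=J(I_\eps)=J(I'[\eps])=J(I)[\eps]\ .\qedhere$$
\end{proof}

\section{The weights of the torus.}

In this section $I$ satisfies (H) and $T$ is as in
Proposition~\ref{torus}(ii). We regard elements of $\ft$ as linear forms on
$\ft^*$. Let $\sigma\in\ft$ be defined by $\sigma(b_j)=1$ for all $j$, and write
$$\sigma(a_i)=1-\lambda_i\ ,\qquad\sigma(c_l)=1+\mu_l\ .$$
Then \eqref{HK} gives $\sum\lambda_i-\sum\mu_l=1$ and
$\sum\lambda_i^2+\sum\mu_l^2=1$.

Let $\bE$ be the rational vector space with basis
$\ba_1,\dots,\ba_m,\bc_1,\dots,\bc_t$. We map it to $\ft^*$ by
$\ba_i\mapsto a_i$, $\bc_l\mapsto c_l$. This map is surjective by \eqref{HK},
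so its kernel has dimension one. Polarizing \eqref{HK} against $\sigma$, we see
that the kernel is spanned by
$$\rho=\sum\lambda_i\ba_i-\sum\mu_l\bc_l\ .$$
For $\nu\in\bE$ let $|\nu|^2$ be the sum of the squares of the coordinates and
let $D(\nu)$ be the sum of the coordinates. Define a quadratic form $q$ and a
linear form $\ell$ by
\begin{equation}\label{forms}
q(\nu)=|\nu|^2-D(\nu)^2\ ,\qquad\ell(\ba_i)=1\ ,\quad\ell(\bc_l)=2\ .
\end{equation}
We use the same letter for a quadratic form and its bilinear form. Then
$q(\rho)=0$ and $\sigma(\nu)=-q(\rho,\nu)$. Put
$$\kappa=\ell(\rho)\ ,\qquad
\Omega(\nu)=\kappa\,q(\nu)+2\,\ell(\nu)\,\sigma(\nu)\ .$$
Adding a multiple of $\rho$ to $\nu$ does not change $\Omega(\nu)$. So $\Omega$
is a quadratic form on $\ft^*$.

A standard link formed from a homogeneous basis is again homogeneous, if we
give $z_{ji}$ the weight $a_j-a_i$. With $\alpha=a_1+a_2+a_3$, its resolution
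has the weights
\begin{equation}\label{newweights}
F_1':\ a_1,\,a_2,\,a_3,\ \alpha-c_l\ ;\qquad F_2':\ \alpha-b_j\ ;\qquad
F_3':\ \alpha-a_i\quad(i>3)\ .
\end{equation}
In what follows $T,\sigma,\kappa$ and $\Omega$ always refer to the original
ideal $I$.

\begin{lemma}\label{lattice}
Let $a_i',b_j',c_l'$ be the weights of an ideal obtained from $I$ by a sequence
of homogeneous standard links. Then

(a) $b:=\sigma(b'_j)$ is positive and independent of $j$, and
$\kappa=b-\sum_l(\sigma(c'_l)-b)$;

(b) $\Omega(a'_i)=2\sigma(a'_i)$, and $\Omega(a'_i+a'_j-c'_l)=2\kappa$ for
$i\ne j$;

(c) any three of the $a'_i$ span a space of dimension at least two.
\end{lemma}

\begin{proof}
Applying the formulas \eqref{newweights} for $F_1'$ and $F_3'$ to the $\ba_i$
and $\bc_l$ gives a new basis of $\bE$. Each new vector has $q=0$, and any two
distinct ones have product $-1$. Moreover $\ell$ equals $1$ on those belonging
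to $F_1'$ and $2$ on those belonging to $F_3'$. So $q$ and $\ell$ have the form
\eqref{forms} in the new basis too, and this persists under further links. We
get (b) and (c).

Write $\rho=\sum\lambda_i'\ba_i'-\sum\mu_l'\bc_l'$ in such a basis, and let
$b=\sum\lambda'_i-\sum\mu'_l$. From $\sigma=-q(\rho,-)$ and $q(\rho)=0$ we get
$$\sigma(a_i')=b-\lambda_i'\ ,\qquad\sigma(c_l')=b+\mu_l'\ ,\qquad
\sum\lambda_i'^2+\sum\mu_l'^2=b^2\ .$$
Also $\kappa=\ell(\rho)=b-\sum\mu'_l$. The numbers $\sigma(b_j')$ are all equal
by \eqref{newweights}, and their sum is $pb$ by \eqref{HK}. The next link
replaces $b$ by $2b-\lambda_1'-\lambda_2'-\lambda_3'$, which is at least
$(2-\sqrt3)\,b$ when $b>0$. This proves (a) by induction.
\end{proof}

\begin{proposition}\label{identity}
Suppose in addition that $I$ is generically a CI and $\fo(I)=0$. Then the
weights $\gamma_1,\dots,\gamma_n$ of the variables satisfy
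$$\sum_{i=1}^n\sigma(\gamma_i)\,\bigl(\Omega(\gamma_i)-2\kappa\bigr)=0\ .$$
\end{proposition}

\begin{proof}
Let $\Theta(\gamma)=\sigma(\gamma)(\Omega(\gamma)-2\kappa)$, an odd polynomial
of degree at most three. The weights of $\fl$ are of the form $a_i-a_{i'}$,
$b_j-b_{j'}$ or $c_l-c_{l'}$. On each of them either $\sigma=0$ or
$\Omega=2\kappa$, so $\Theta[\fl]=0$. By Proposition~\ref{torus}(iii) and
Lemma~\ref{char}(b) it suffices to show
\begin{equation}\label{goal}
\sum_{i,j}\Theta(b_j-a_i)+\sum_{j,l}\Theta(c_l-b_j)-\sum_{i,l}\Theta(c_l-a_i)
=3\,\Theta[A]\ .
\end{equation}

Put $s=\sum\mu_l$ and $\eta=\sum\mu_l^2$. Then $\kappa=1-s$,
$\sum\lambda_i=1+s$ and $\sum\lambda_i^2=1-\eta$. The linear form
$\tau=\ell-\kappa D$ kills $\rho$, so it is defined on $\ft^*$. It satisfies
$$\tau(a_i)=s\ ,\qquad\tau(c_l)=1+s\ ,\qquad\sum_j\tau(b_j)=ms+t(1+s)\ .$$
Let $\|\cdot\|$ be the Euclidean norm on $\ft^*$ for which the $b_j$ are
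orthonormal. By \eqref{HK}, $\ft$ is embedded isometrically in $\bE^*$ as the
hyperplane orthogonal to the unit vector $\rho$. The Euclidean product of $\nu$
and $\rho$ is $D(\nu)-\sigma(\nu)$. Hence
$\|\cdot\|^2=q+2D\sigma-\sigma^2$, that is,
$$\Omega=\kappa\,(\|\cdot\|^2+\sigma^2)+2\sigma\tau\ .$$
If $\gamma$ is one of the $a_i$ or $c_l$, then
$\|\gamma\|^2=2\sigma(\gamma)-\sigma(\gamma)^2$. The scalar products of $\gamma$
with the $b_j$ add up to $\sigma(\gamma)$. So
$$\sum_j\bigl(\|b_j-\gamma\|^2+\sigma(b_j-\gamma)^2-2\bigr)=-2\sigma(\gamma)\ .$$
Using this, and $\Omega(c_l-a_i)=2\kappa+2(\lambda_i+\mu_l)$, we find
\begin{align*}
\sum_{i,j}\Theta(b_j-a_i)&=\sum_i\lambda_i\bigl(-2\kappa(1-\lambda_i)
+2\lambda_i(t+s)\bigr)=-2\kappa(1+s)+2(1+t)(1-\eta)\ ,\\
\sum_{j,l}\Theta(c_l-b_j)&=\sum_l\mu_l\bigl(-2\kappa(1+\mu_l)
+2\mu_l(m-1-s)\bigr)=-2\kappa s+2(m-2)\eta\ ,\\
\sum_{i,l}\Theta(c_l-a_i)&=2\sum_{i,l}(\lambda_i+\mu_l)^2
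=2t(1-\eta)+2m\eta+4s(1+s)\ .
\end{align*}
So the left side of \eqref{goal} is $-6(s+\eta)$.

On the other hand $\Omega(a_i)=2\sigma(a_i)$, $\Omega(c_l)=4\sigma(c_l)$ and
$\Theta(b_j)=2\tau(b_j)$. By \eqref{HK}, both
$\sum\sigma(a_i)+\sum\sigma(c_l)$ and $\sum\sigma(a_i)^2+\sum\sigma(c_l)^2$
equal $p$, and $\sum\sigma(c_l)^2=t+2s+\eta$. Thus
$$\Theta[A]=-2p-2(t+2s+\eta)+2\kappa p+2(ms+t+ts)=-2(s+\eta)\ .\qedhere$$
\end{proof}

\begin{example}
For the $4\times4$ Pfaffians of a generic skew symmetric $5\times5$ matrix we
have $\lambda_i=1/3$, $\mu_1=2/3$ and $\kappa=1/3$. The variable $x_{ij}$ has
weight $c_1-a_i-a_j$, so every term of the sum is zero.
\end{example}

\section{Smooth points of the Hilbert scheme.}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Suppose the theorem is false, and choose a counterexample $I\subset S$ with
$\dim N\otimes k$ as small as possible. If a derivation preserving $I$ does not
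vanish at the origin, then $S=S_1[[x]]$ and $I$ is extended from $S_1$ by
Zariski's lemma \cite{Z}. We may then replace $S$ by $S_1$. So we assume
$\fo(I)=0$ and $n=\dim N\otimes k$. Let $F$ be minimal, and let
$T,\sigma,\kappa,\Omega$ be as in Section 4. No ideal obtained from $I$ by
standard links is licci, and in particular none is the unit ideal.

\medskip\noindent{\it Step 1. The ideal is licci along the axes.}
Let $x$ be a member of any homogeneous system of coordinates, of weight
$\chi\neq0$, and let $y$ stand for the other coordinates. In a homogeneous
power series each monomial in $y$ occurs with at most one power of $x$. So $I$
and $F$, and all homogeneous standard links, are defined over $k[x][[y]]$ or
$k[x][[y,z]]$. Let $Q$ be the point $x=1$ on the $x$-axis. By an ideal at $Q$ we
mean its extension to the complete local ring of $Q$.

A finitely generated $T(k)$-equivariant $k[x][[y]]$-module which vanishes at
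the origin is zero. Indeed a non-empty closed stable subset meets the axis, and
therefore contains the origin. Apply this to the homology of $F$, to the
cokernel in (H1), and to the $\Ext$-modules whose vanishing expresses (H2) and
the bounds on the codimensions of $V(I)$ and of its non-CI locus. We see that
at $Q$ the ideal $I$ is either the unit ideal or again satisfies the hypotheses
of the theorem. In the second case $T$ provides a derivation which preserves
$I$ and does not vanish at $Q$. Then $N$ has fewer than $n$ generators at $Q$,
and $I$ is licci there by minimality.

Now apply Propositions~\ref{keep} and \ref{choose} repeatedly at $Q$, using the
homogeneous bases. We obtain homogeneous standard links
\begin{equation}\label{chain}
I=I_0,\ I_1,\ \dots,\ I_h\qquad(h\ge0)
\end{equation}
such that $I_h$ is the unit ideal at $Q$. For $j<h$ the ideal $I_j$ vanishes at
$Q$ and satisfies (H) there, and $\fo(I_j)$ at $Q$ contains the directions of
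all the adjoined variables. In particular, by Lemma~\ref{generic}(a),
\begin{equation}\label{axis}
J(I)\text{ does not vanish identically on the $x$-axis.}
\end{equation}

\medskip\noindent{\it Step 2. Restriction to an axis.}
Restrict the resolution of $I_h$ to the $x$-axis. This gives a complex of
graded free $k[x]$-modules which is exact after inverting $x$. It is therefore
a direct sum of two-term complexes given by powers of $x$. Hence, after
renumbering, the weights $b_j'$ of $F_2$ split into $m'-1$ weights $b'_i$ and
$t'$ weights $b'_l$, and the weights of $F_1$ and $F_3$ are
$$F_1:\ e\chi,\ \ b'_i-e_i\chi\ ;\qquad F_3:\ b'_l+e'_l\chi\ .$$
Here $m',t'$ are the ranks of $F_1,F_3$ for $I_h$, the $e_i,e'_l$ are
non-negative integers, and $I_h$ restricts to the ideal $(x^e)$, with $e\ge1$.
Put $M=e^2+\sum e_i^2+\sum e_l'^2$. The equations \eqref{HK} become
$$e=\sum e_i-\sum e_l'\ ,\qquad
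M\chi=2\Bigl(\sum e_ib'_i-\sum e_l'b'_l\Bigr)\ .$$
The first shows that $M$ is even. By Lemma~\ref{lattice}(a) the second gives
$\sigma(\chi)=2be/M>0$, and then
$$\kappa=b-\sigma(\chi)\sum e_l'=\frac{P\,\sigma(\chi)}{2e}\ ,\qquad
\text{where }P=M-2e\sum e'_l\text{ is an even integer.}$$
Since $e\chi$ is the weight of a generator, Lemma~\ref{lattice}(b) gives
$\Omega(\chi)=2\sigma(\chi)/e$. Consequently
\begin{equation}\label{term}
\sigma(\chi)\bigl(\Omega(\chi)-2\kappa\bigr)=(2-P)\,\sigma(\chi)^2/e\ .
\end{equation}

\medskip\noindent{\it Step 3. All terms vanish.}
By Proposition~\ref{identity} the numbers \eqref{term}, taken over the
variables of non-zero weight, add up to zero. There are such variables, because
$T$ acts non-trivially on $F\otimes k$. For each of them $P$ has the sign of
$\kappa$. If $\kappa\le0$, all terms are positive, which is impossible. So
$\kappa>0$ and every $P$ is at least $2$. Then no term is positive, and every
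$P$ equals $2$. Thus each variable of weight $\chi\ne0$ satisfies
\begin{equation}\label{root}
\Omega(\chi)=2\kappa\ ,\qquad\sigma(\chi)=e_\chi\kappa\ ,
\end{equation}
where $e_\chi$ is the exponent $e$ of Step 2. Moreover
\begin{equation}\label{two}
e_\chi\ge2\ ,
\end{equation}
since otherwise $I_h$ would contain an element of order one and be licci.

\medskip\noindent{\it Step 4. The contradiction.}
The weights of the variables span $\ft^*$, since a subtorus acting trivially on
$S$ acts trivially on $\Tor^S(A,k)$. If the axis of a variable is not contained
in $V(I)$, its weight is proportional to some $a_i$. If this held for all
variables of non-zero weight, we would get $p\le m$. Then $t=1$, and $I$ would
be Gorenstein, hence licci. So we can choose $x$, of weight $\chi\ne0$, with
its axis in $V(I)$. Then $h\ge1$ in \eqref{chain}. Put $e=e_\chi$.

Let $I^\sharp$ be the extension of $I_{h-1}$ to the ring of $I_h$. Let
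$f_1,f_2,f_3$ be the elements which link $I^\sharp$ to $I_h$, of weights
$a_1',a_2',a_3'$. They vanish on the axis. Hence one of the other generators
$g$ of $I_h$ restricts to a non-zero multiple of $x^e$, and by
\eqref{newweights}
$$e\chi=a_1'+a_2'+a_3'-c'$$
for a weight $c'$ in the last term of the resolution of $I^\sharp$. By
Lemma~\ref{lattice}(c) we may assume that $a_1'$ is not a multiple of $\chi$.

At $Q$ we have $I^\sharp=(f_1,f_2,f_3)$, since the link is the unit ideal. So
(H1) at $Q$ gives $df_1(Q)\neq0$. This covector kills $\fo(I^\sharp)$, which
contains the directions of all adjoined variables. Modulo the square of the
ideal of the axis we therefore have
\begin{equation}\label{linear}
f_1\equiv\sum_j\xi_j\,x^{r_j}x_j\ ,\qquad\xi_j\in k^*,
\end{equation}
where the sum is non-empty and the $x_j$ are variables of $S$ other than $x$.

Consider one term, let $r=r_j$, and let $\gamma=a_1'-r\chi\ne0$ be the weight
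of $x_j$. Then \eqref{root} applies to both $\chi$ and $\gamma$. Put
$v=\Omega(\chi,\gamma)/\kappa$. Lemma~\ref{lattice}(b), applied to
$a_1'=r\chi+\gamma$ and to $a_2'+a_3'-c'=(e-r)\chi-\gamma$, gives
$$r^2+rv+1=re+e_\gamma\ ,\qquad(e-r)(e-r-v)=0\ .$$
If $v=e-r$, the first equation says $e_\gamma=1$, contrary to \eqref{two}.
Hence $r=e$. So all $r_j$ in \eqref{linear} equal $e$, and all $x_j$ occurring
there have the same weight $\gamma=a_1'-e\chi$.

By Proposition~\ref{keep}, $I^\sharp$ satisfies (H1) at the origin. So
Lemma~\ref{flow} gives a derivation $\theta$ which preserves $J(I^\sharp)$ and
has $\theta(f_1)\equiv g\pmod{I^\sharp}$. Both properties pass to the
homogeneous component of weight $-\gamma$, and we replace $\theta$ by it.
Restricting the congruence to the axis and using \eqref{linear}, we find that
$\sum\xi_j\theta(x_j)$ is a non-zero constant there. So $\theta(x_j)(0)\ne0$
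for some $j$.

Now consider the integral curve of $\theta$ through the origin, that is, the
homomorphism
$$\psi:S\to k[[w]]\ ,\qquad\psi(f)=\sum_{i\ge0}\theta^i(f)(0)\,w^i/i!\ .$$
It kills $J(I)$, because $J(I^\sharp)$ is the extension of $J(I)$ and is a
proper $\theta$-stable ideal. It is equivariant if $w$ has weight $\gamma$, and
$\psi(x_j)$ is a non-zero multiple of $w$. Subtracting multiples of powers of
$x_j$ from the other coordinates, we get a homogeneous system of coordinates in
which $\ker\psi$ is the ideal of the $x_j$-axis. So $J(I)$ vanishes on an axis
of non-zero weight. This contradicts \eqref{axis}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The implication (ii) $\Rightarrow$ (i) is known (\cite{Bu}, \cite{K88},
\cite{JRS}), and (iii) $\Rightarrow$ (i) is clear. Suppose (i). Let $X$ be a
smooth irreducible open neighbourhood of $(A)$, and let
$\mathcal Z\subset X\times\bA^3$ be the universal family, with ideal
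$\mathcal I$ and projection $\pi:\mathcal Z\to X$. The ideal $\mathcal I$ is
perfect of grade three.

The fibres of $\pi_*(\mathcal I\otimes\omega_{\mathcal Z})$ are dual to the
tangent spaces of $X$. They have constant dimension, so this sheaf is locally
free and $\mathcal I\otimes\omega_{\mathcal Z}$ is Cohen-Macaulay. By duality
the direct image of the normal sheaf of $\mathcal Z$ is the dual bundle. The
vector fields of $X$ map isomorphically onto its fibres. Hence $\mathcal I$
satisfies (H) in the complete local ring of every closed point of $\mathcal Z$.

By Corollary~\ref{gci}, $\mathcal I$ is a CI at the smooth points of
$\mathcal Z_{\rm red}$, so it is generically a CI. The general fibre of $\pi$ is
then a local complete intersection, hence smoothable, and (iii) follows. By
Theorem~\ref{rigid}, $\mathcal I$ is licci at every point. By
Lemma~\ref{generic}(a) so is its specialization $I$.
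\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
The second equivalence is Lemma~\ref{tangent}(b). If $I$ is licci, then so is
$\bar I$ by Lemma~\ref{generic}(a), and Theorem~\ref{main} gives the dimension
of $\Hom(\bar I,\bar A)$. Conversely, $A$ is a flat deformation of $\bar A$ over
the power series ring in the parameters, and its generic fibre is a local
complete intersection. So $\bar A$ is smoothable. If
$\dim\Hom(\bar I,\bar A)=3\length\bar A$, then $\bar I$ is licci by
Theorem~\ref{main}, and $I$ is licci by Lemma~\ref{generic}(a).
\end{proof}

\begin{remark}
(a) It is essential to allow all deformations. The scheme $\GradAlg^H(k[x,y,z])$
of \cite{K07} is a reduced point for $H=(1,3)$, but $(x,y,z)^2$ is not licci.
Its tangent space in $\Hilb^4(\bA^3)$ has dimension $18$.

(b) The links in Theorem~\ref{main} and Corollary~\ref{maincor} are local. For
a graded ideal we do not claim that they can be chosen homogeneous.

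(c) Characteristic zero is used throughout, in particular in Section 2. We do
not know whether the results hold in positive characteristic.
\end{remark}

\end{document}
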